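# The sharp isoperimetric inequality for varifolds in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the isoperimetric inequality with the Euclidean constant for the set where a general varifold has density at least one, in every dimension and codimension. In particular, the sharp isoperimetric inequality holds for all compact minimal submanifolds of Euclidean space. For the maximal-function inequality of Menne and Scharrer, we lower the constant from more than $m5^m$ times the Euclidean constant to twice the Euclidean constant, and we show that the factor two is asymptotically optimal.

## 1. Introduction

Let $2\le m\le n$, let $\omega_m$ be the volume of the unit ball in $\mathbb R^m$, and let
$$c_m=\frac1{m\,\omega_m^{1/m}}$$
be the Euclidean isoperimetric constant. Balls $B(a,r)$ are open.

Throughout, $V$ is an $m$-dimensional varifold in $\mathbb R^n$, not necessarily rectifiable. We assume that its weight measure $\mu$ is finite and that its total first variation
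$$\|\delta V\|=\sup\Big\{\int \operatorname{tr}(P\,DX(x))\,dV(x,P):\ X\in C_c^\infty(\mathbb R^n,\mathbb R^n),\ |X|\le1\Big\}$$
is finite. Here an $m$-plane $P$ is identified with the orthogonal projection onto it. Put
$$\Theta^*(x)=\limsup_{r\to0}\frac{\mu(\bar B(x,r))}{\omega_mr^m},\qquad M(x)=\sup_{\bar B(a,r)\ni x}\frac{\mu(\bar B(a,r))}{\omega_mr^m}.$$

### Previous results

Extending work of Allard [1] and Michael–Simon [14], Menne and Scharrer [13, Theorem 3.5] proved
$$\mu(\{M\ge d\})^{1-1/m}\le\gamma(m)\,d^{-1/m}\|\delta V\|\qquad(d>0).\tag{1}$$
They showed that the best constant $\gamma(m)$, taken over all $n$ and $V$, satisfies
$$c_m\le\gamma(m)\le m\,5^m3^{1/(m-1)}c_m .$$
They left open whether $\gamma(m)$ equals the best constant in the earlier, density form of the inequality [13, Remark 3.9].

The sharp constant $c_m$ was known in the following cases.

- Almgren [3] obtained it for area-minimizing currents in all codimensions.
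- Brendle [5] obtained it for smooth submanifolds of codimension at most two. Han and Xu [9] extended this to codimension at most four.
- Santilli [16] and Tsiamis [17] obtained it in codimension at most two for integral varifolds and certain other $C^2$-rectifiable varifolds; see also Gaudet [8]. Their constants degenerate as the codimension tends to infinity.

In arbitrary codimension, Xu and Zhu [18] proved the sharp $L^p$ Sobolev inequality on complete minimal submanifolds for $2\le p<m$; see also Case and Mengesha [6] for the sharp $L^2$ Michael–Simon inequality. To my knowledge, the isoperimetric case $p=1$ has remained open in codimension five and higher, even for smooth minimal submanifolds.

### New results

**Theorem 1.** *Let $B(a_i,r_i)$ be countably many balls, with weights $b_i>0$ such that $\sum b_ir_i^m<\infty$. If $\sum_i b_i\mathbf 1_{B(a_i,r_i)}\ge1$ on a Borel set $E$, then*
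$$m\,\mu(E)\le\Big(\sum_i b_ir_i^m\Big)^{1/m}\|\delta V\| .$$

**Theorem 2.** *For all $2\le m\le n$ and $d>0$,*
$$\mu(\{\Theta^*\ge d\})^{1-1/m}\le c_m\,d^{-1/m}\|\delta V\|.$$
*Equality holds for a flat round disc of multiplicity $d$.*

**Corollary 3.** *Let $\Sigma$ be a nonempty compact $m$-manifold, possibly with boundary, smoothly immersed in $\mathbb R^n$ with mean curvature vector $H$. Then*
$$|\partial\Sigma|+\int_\Sigma|H|\ \ge\ m\,\omega_m^{1/m}\,|\Sigma|^{1-1/m},\tag{2}$$
*with equality only for a flat round disc. For smooth $f\ge0$ on $\Sigma$,*
$$\int_\Sigma(|\nabla f|+f|H|)+\int_{\partial\Sigma}f\ \ge\ m\,\omega_m^{1/m}\,\|f\|_{L^{m/(m-1)}(\Sigma)}.\tag{3}$$

**Theorem 4.**

(a) *Inequality (1) holds with $\gamma(m)\le2c_m$.*

(b) *We have $\gamma(m)\ge2m^{-2/m}(1+1/m)^{-2}c_m$. Hence $\gamma(m)/c_m\to2$ as $m\to\infty$.*

(c) *We have $\gamma(m)>c_m$ for every $m\ge4$.*

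(d) *Let $m=2$ and $Z_d=\{x:\mu(\bar B(x,r))\ge d\pi r^2\text{ for some }r>0\}$. Then the sharp inequality $\mu(Z_d)^{1/2}\le c_2d^{-1/2}\|\delta V\|$ holds.*

Theorems 2 and 4(c) show that the two constants compared in [13, Remark 3.9] differ for $m\ge4$. Part (d) concerns the centred form of (1), stated in the introduction of [13].

We do not determine $\gamma(m)$ exactly for fixed $m$. Nor do we extend to all codimensions Brendle's refinement of (3) with integrand $(|\nabla f|^2+f^2|H|^2)^{1/2}$, or the density-weighted refinement in [16].

### Method

We construct a function $u$ on $\mathbb R^n$ with a sharp Lipschitz bound. Its Hessian has nonnegative trace on every $m$-plane, and trace at least $m$ at points of the given set. We then test the first variation with $\nabla u$.

The construction starts from a Riesz potential $W$ and takes lower envelopes $W_s$ of its Kelvin transforms, corrected by quadratic polynomials. These envelopes satisfy a Hamilton–Jacobi inequality in $s$. Integrating that inequality bounds the gradient of a weighted average of the $W_s$.

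Several known ideas enter. The Hessian condition is $p$-plurisubharmonicity in the sense of Harvey and Lawson [10]. Lemma 9 is the classical covariance of the conformal Hessian, as used in the method of moving spheres [12]. The envelope argument is in the spirit of Ishii and Lions [11]. The family $W_s$ is modelled on Hele-Shaw flow, where the factor two of Proposition 7(b) has a counterpart in work of Sakai [15]. The averaging was suggested by the line of image charges in the Neumann function of a ball, which also appears in Brendle's vector field in [4].

If $n=m$, we regard $V$ as a varifold in $\mathbb R^{n+1}$, which does not change $\|\delta V\|$. So we assume $n>m$ when proving upper bounds.

## 2. Test functions

For a real number $p\in[2,n)$, let $\mathcal A_p$ be the set of symmetric $n\times n$ matrices $S$ with $0\le S\le I$ and $\operatorname{tr}S=p$. Write $L_Su=\operatorname{tr}(S\,D^2u)$. We allow real $p$ only in order to reach $p=2$ as a limit.

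Call an open set $\Omega\subset\mathbb R^n$ **$(p,R)$-admissible** if there is an $R$-Lipschitz function $u:\mathbb R^n\to\mathbb R$ such that, for every $S\in\mathcal A_p$,
$$L_Su\ge0\ \text{ in }\mathbb R^n,\qquad L_Su\ge p\ \text{ in }\Omega,$$
in the sense of distributions.

**Lemma 5.** *If $\Omega$ is $(m,R)$-admissible, then $m\mu(\Omega)\le R\|\delta V\|$.*

*Proof.* Let $K\subset\Omega$ be compact. After mollifying, $u$ is smooth, $|\nabla u|\le R$, and $L_Pu\ge m\mathbf 1_K$ everywhere for every $m$-plane $P$. Choose $\chi\in C_c^\infty(\mathbb R^n,[0,1])$ with $\chi=1$ on $K$ and $|\nabla\chi|\le\eta$. Testing with $X=\chi\nabla u$ gives
$$m\mu(K)\le\int\chi\,L_Pu\,dV\le R\|\delta V\|+R\eta\,\mu(\mathbb R^n).$$
Let $\eta\to0$ and exhaust $\Omega$ by compact sets. ∎

**Lemma 6.** *Let $\Omega_j$ be $(p_j,R_j)$-admissible, where $p\le p_j\to p$ and $R_j\to R$. Suppose that each compact subset of the open set $\Omega$ lies in $\Omega_j$ for all large $j$. Then $\Omega$ is $(p,R)$-admissible.*

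*Proof.* Normalize the corresponding functions by $u_j(0)=0$. A subsequence converges locally uniformly to an $R$-Lipschitz function $u$. Given $S\in\mathcal A_p$, put
$$S_j=S+\frac{p_j-p}{n-p}(I-S)\in\mathcal A_{p_j}.$$
Then $L_{S_j}u_j\to L_Su$ as distributions along the subsequence, so both inequalities pass to the limit. ∎

Sections 3–5 prove the following statement, which does not involve varifolds.

**Proposition 7.** *Let $2\le p<n$, and let $B_i=B(a_i,r_i)$ be finitely many balls.*

(a) *If $b_i>0$, then the open set $\{\sum b_i\mathbf 1_{B_i}\ge1\}$ is $(p,R)$-admissible with $R^p=\sum b_ir_i^p$.*

(b) *If $\lambda$ is a finitely supported positive measure with $\lambda(B_i)\ge(2r_i)^p$ for all $i$, then $\bigcup B_i$ is $(p,R)$-admissible with $R^p=\lambda(\mathbb R^n)$.*

## 3. Envelopes of Kelvin transforms

In Sections 3 and 4 we fix $2<p<n$ and write
$$k=p-2.$$
For a smooth positive function $\varphi$ and $S\in\mathcal A_p$, define
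$$Q_S\varphi=L_S\varphi+\frac pk\,\frac{\langle(I-S)\nabla\varphi,\nabla\varphi\rangle}{\varphi}.$$
Since $0\le I-S\le I$,
$$L_S\varphi\le Q_S\varphi\le L_S\varphi+\frac pk\frac{|\nabla\varphi|^2}{\varphi}.\tag{4}$$
Substituting $\varphi=h^{-k/2}$ gives
$$Q_S\varphi=-\frac k2\,h^{-k/2-2}\operatorname{tr}(S\,C[h]),\qquad C[h]=h\,D^2h-\tfrac12|\nabla h|^2I.\tag{5}$$
For $h=|x-z|^2+\varepsilon$ with $\varepsilon\ge0$, we have $C[h]=2\varepsilon I$. Hence, wherever $h>0$,
$$Q_S\big[(|x-z|^2+\varepsilon)^{-k/2}\big]\le0.\tag{6}$$

An **upper support** of a function $W$ at $x$ is a smooth function $\varphi$, defined near $x$, with $\varphi\ge W$ and $\varphi(x)=W(x)$. We use two further definitions.

- The class $\mathcal K$ consists of the bounded Lipschitz functions $W$ on $\mathbb R^n$ with $\inf W>0$ that have, at every $x$, an upper support $\varphi$ with $Q_S\varphi(x)\le0$ for all $S\in\mathcal A_p$.
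- For $\kappa\ge0$, a function is **$\kappa$-strict at $x$** if it has an upper support $\varphi$ at $x$ with $L_S\varphi(x)\le-pk\kappa$ for all $S\in\mathcal A_p$.

The Cauchy–Schwarz inequality gives $Q_S(\varphi_1+\varphi_2)\le Q_S\varphi_1+Q_S\varphi_2$. Thus $\mathcal K$ is closed under sums. It also contains the positive constants and is closed under positive multiples and finite minima.

By (4), every member of $\mathcal K$ is $0$-strict everywhere. Strictness constants add under sums and scale under positive multiples.

**Lemma 8.** *If a continuous function $W$ is $\kappa$-strict at every point of an open set $\Omega$, then $L_SW\le-pk\kappa$ in $\Omega$ as distributions, for all $S\in\mathcal A_p$.*

*Proof.* Adding $\frac k2\kappa|x|^2$ reduces to $\kappa=0$. Positive definite matrices are dense in $\mathcal A_p$, since this convex set contains $\frac pnI$. So we may assume $S>0$ and, after a linear change of variables, $L_S=\Delta$.

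If $g$ is harmonic and $\eta>0$, then $W-g-\eta|x|^2$ has an upper support with negative Laplacian at every point. It therefore has no local minimum. Letting $\eta\to0$ shows that $W$ satisfies the comparison principle with harmonic functions. Thus $W$ is superharmonic. ∎

**Lemma 9.** *Let $\iota(x)=a+\rho^2(x-a)/|x-a|^2$, and fix $x\ne a$. Let $\varphi$ be smooth and positive near $y=\iota(x)$, with $Q_S\varphi(y)\le0$ for all $S\in\mathcal A_p$. Then*
$$\tilde\varphi=(\rho/|\cdot-a|)^k\,\varphi\circ\iota$$
*satisfies $Q_S\tilde\varphi(x)\le0$ for all $S\in\mathcal A_p$.*

*Proof.* By translation and scaling, assume $a=0$ and $\rho=1$. Put $h=\varphi^{-2/k}$ and $\tilde h=\tilde\varphi^{-2/k}=|x|^2\,h\circ\iota$. Let $J=I-2x\otimes x/|x|^2$. This is a reflection, and $D\iota=|x|^{-2}J$. With $h$ and its derivatives evaluated at $y$, differentiation gives
$$\nabla\tilde h=2hx+J\nabla h,\qquad D^2\tilde h=2(h-y\cdot\nabla h)I+|x|^{-2}J\,D^2h\,J,$$
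$$\tfrac12|\nabla\tilde h|^2=2|x|^2h\,(h-y\cdot\nabla h)+\tfrac12|\nabla h|^2.$$
Hence $C[\tilde h](x)=J\,C[h](y)\,J$. Since $JSJ\in\mathcal A_p$, the claim follows from (5). ∎

For $W\in\mathcal K$ and $\kappa>0$, define
$$T_\kappa W(x)=\min_{t\ge0,\ \xi\in\mathbb R^n}\Big\{(1+t)^{k/2}\,W(x+\sqrt t\,\xi)+\frac k2\kappa|\xi|^2\Big\}.\tag{7}$$
The minimum exists because $\inf W>0$, and $\inf W\le T_\kappa W\le W$. Every minimizer satisfies
$$(1+t)^{k/2}\le\frac{\sup W}{\inf W},\qquad \frac k2\kappa|\xi|^2\le\sup W.$$
It follows that $(x,\kappa)\mapsto T_\kappa W(x)$ is Lipschitz on $\mathbb R^n\times[\kappa_0,\infty)$ for each $\kappa_0>0$.

**Lemma 10.** *Let $W\in\mathcal K$ and $\kappa>0$.*

(i) *$T_\kappa W\in\mathcal K$.*

(ii) *$T_\kappa W$ is $\kappa$-strict at $x$ if $T_\kappa W(x)<W(x)$, and also if $W$ is $\kappa$-strict at $x$.*

(iii) *Each of the following holds wherever the derivatives in it exist:*
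$$|\nabla T_\kappa W|^2\le k^2\kappa\,T_\kappa W,\tag{8}$$
$$|\nabla T_\kappa W|^2\le k^2\kappa\Big(T_\kappa W-\frac pk\,\kappa\,\partial_\kappa T_\kappa W\Big).\tag{9}$$

*Proof.* Fix $x$. Note that a function differentiable at $x$ has the same gradient there as any of its upper supports.

*Case 1: $T_\kappa W(x)=W(x)$.* Every upper support $\varphi$ of $W$ at $x$ is also one of $T_\kappa W$. This gives (i) and (ii) at $x$.

Take $\xi=\sqrt t\,v$ in (7). For small $t\ge0$,
$$W(x)\le(1+t)^{k/2}\varphi(x+tv)+\tfrac k2\kappa t|v|^2,$$
with equality at $t=0$. Differentiating at $t=0$ gives
$$0\le\tfrac k2W(x)+\nabla\varphi(x)\cdot v+\tfrac k2\kappa|v|^2.$$
The choice $v=-\nabla\varphi(x)/(k\kappa)$ proves (8). The function $\kappa'\mapsto T_{\kappa'}W(x)$ attains its maximum $W(x)$ at $\kappa$. Its derivative there vanishes if it exists, so (9) follows.

*Case 2: $T_\kappa W(x)<W(x)$.* A minimizer in (7) has $t>0$ and $\xi\ne0$. Put $v=\xi/\sqrt t$ and $y=x+tv$. Let $\varphi$ be an upper support of $W$ at $y$ as in the definition of $\mathcal K$. For $y'$ near $y$, $t'>0$ and any $x'$, we have
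$$T_\kappa W(x')\le F(x',y',t'):=(1+t')^{k/2}\varphi(y')+\frac{k\kappa}{2t'}|x'-y'|^2,$$
with equality at $(x,y,t)$. So the derivatives of $F$ in $y'$ and $t'$ vanish at that point. The equation for $t'$ reads
$$(1+t)^{k/2-1}W(y)=\kappa|v|^2.$$
Therefore
$$T_\kappa W(x)=\kappa|v|^2\Big(1+\frac p2t\Big).\tag{10}$$

Put $a=x-v$ and $\rho^2=(1+t)|v|^2$, and let $\iota$ be the inversion in $\partial B(a,\rho)$. Then $\iota(x)=y$. For $x'$ near $x$, define
$$\begin{aligned}\psi(x')&=F\Big(x',\,\iota(x'),\,\frac{\rho^2}{|x'-a|^2}-1\Big)\\&=\Big(\frac\rho{|x'-a|}\Big)^k\varphi(\iota(x'))+\frac k2\kappa\big(\rho^2-|x'-a|^2\big).\end{aligned}$$
This is an upper support of $T_\kappa W$ at $x$. The second expression, Lemma 9 and (4) give
$$L_S\psi(x)\le-pk\kappa\qquad(S\in\mathcal A_p),$$
which proves (ii).

The first expression and the chain rule give $\nabla\psi(x)=-k\kappa v$. By (10), $|\nabla\psi(x)|^2\le k^2\kappa\,\psi(x)$, which proves (8). With (4), it also gives $Q_S\psi(x)\le-pk\kappa+pk\kappa=0$. This proves (i).

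Finally, using the same $(t,\xi)$ for other parameters $\kappa'>0$ shows that
$$T_{\kappa'}W(x)\le T_\kappa W(x)+\tfrac k2(\kappa'-\kappa)\,t|v|^2.$$
Thus $\partial_\kappa T_\kappa W(x)=\frac k2t|v|^2$ if this derivative exists. By (10), the right side of (9) then equals $k^2\kappa^2|v|^2=|\nabla\psi(x)|^2$. ∎

## 4. The sharp Lipschitz bound

**Proposition 11.** *Given $R,\ell,\eta>0$, there is $\varepsilon_0>0$ with the following property. Suppose that $W\in\mathcal K$ is $1$-strict at every point of an open set $\Omega$, and that*
$$W(y)\le\varepsilon_0+R^p(|y|-\ell)^{-k}\qquad\text{for }|y|>\ell.\tag{11}$$
*Then $\Omega$ is $(p,R+\eta)$-admissible.*

*Proof.* For $N>1$, put
$$C_N=1+k\int_1^Ns^{-3}\,ds.$$
Since $C_N\to p/2$ as $N\to\infty$, we can fix $N$ such that
$$\tfrac p2R^2<C_N(R+\eta)^2.\tag{12}$$
For $1\le s\le N$, let
$$W_s=T_{s^{-p}}W,\qquad u_s=-\frac{s^p}k\,W_s,$$
and form the weighted average
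$$u=\frac1{C_N}\Big(u_1+k\int_1^Nu_s\,s^{-3}\,ds\Big).$$

As $s^{-p}\le1$, Lemma 10 shows that $W_s$ is $0$-strict everywhere and $s^{-p}$-strict in $\Omega$. By Lemma 8, $L_Su_s\ge0$ in $\mathbb R^n$ and $L_Su_s\ge p$ in $\Omega$, for all $S\in\mathcal A_p$. The Lipschitz function $u$ inherits both inequalities. It remains to bound $\nabla u$.

By the theorems of Rademacher and Fubini, for almost every $x$ we may apply (8) at $\kappa=1$, and (9) at $\kappa=s^{-p}$ for almost every $s$. Since $\kappa\partial_\kappa=-\frac1ps\,\partial_s$, we obtain
$$|\nabla u_1|^2\le W_1,\qquad|\nabla u_s|^2\le s^p\Big(W_s+\frac sk\,\partial_sW_s\Big).$$
Because $p=k+2$, the second inequality can be written as
$$k\,s^{-3}|\nabla u_s|^2\le\partial_s\big(s^kW_s\big).$$
Jensen's inequality now gives, almost everywhere,
$$C_N|\nabla u|^2\le|\nabla u_1|^2+k\int_1^N|\nabla u_s|^2s^{-3}\,ds\le N^kW_N.\tag{13}$$

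To estimate $W_N(x)$, choose $\xi$ in (7) with $|\xi|=NR$ and $\xi\cdot x\ge0$. Then $|x+\sqrt t\,\xi|\ge\sqrt t\,NR$. For large $t$, (11) gives
$$N^kW_N(x)\le N^k(1+t)^{k/2}\varepsilon_0+\frac{N^k(1+t)^{k/2}R^p}{(\sqrt t\,NR-\ell)^k}+\frac k2R^2.$$
The middle term tends to $R^2$ as $t\to\infty$, and $R^2+\frac k2R^2=\frac p2R^2$. By (12), we can choose first $t$ large and then $\varepsilon_0$ small so that the right side is at most $C_N(R+\eta)^2$. These choices do not depend on $x$ or $W$. By (13), $u$ is $(R+\eta)$-Lipschitz. ∎

## 5. Proof of Proposition 7

### Part (a) for $p>2$

Define
$$w_i(x)=\begin{cases}r_i^2+\frac k2\big(r_i^2-|x-a_i|^2\big),&x\in B_i,\\[2pt] r_i^p\,|x-a_i|^{-k},&x\notin B_i.\end{cases}$$
Convexity of $\tau\mapsto\tau^{-k/2}$ gives $w_i\le r_i^p|x-a_i|^{-k}$ everywhere. So the latter function is an upper support of $w_i$ at each point outside $B_i$, and (6) applies to it.

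In $B_i$ we have $L_Sw_i=-pk$ and $|\nabla w_i|^2\le k^2w_i$. Hence $Q_Sw_i\le0$ there, by (4).

Thus, for $\varepsilon>0$, the function $w_i+\varepsilon$ belongs to $\mathcal K$ and is $1$-strict in $B_i$. Consequently
$$W=\sum_ib_i(w_i+\varepsilon)$$
belongs to $\mathcal K$ and is $1$-strict in $\{\sum b_i\mathbf 1_{B_i}\ge1\}$. It satisfies (11) if $\ell>\max|a_i|$ and $\varepsilon$ is small. Apply Proposition 11, and let $\eta\to0$ using Lemma 6.

### Part (b) for $p>2$

For $\varepsilon\ge0$, put
$$\phi_\varepsilon(x)=\varepsilon+(|x|^2+\varepsilon)^{-k/2},\qquad\Phi^\varepsilon=\phi_\varepsilon*\lambda,\qquad\Phi_i^\varepsilon=\phi_\varepsilon*(\lambda|_{B_i}).$$
These functions are jointly continuous in $(x,\varepsilon)$, with values in $(0,\infty]$. For $\varepsilon>0$, (6) shows that $\Phi_i^\varepsilon\in\mathcal K$ and $\Phi^\varepsilon-\Phi_i^\varepsilon\in\mathcal K\cup\{0\}$. By Lemma 10(i),
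$$W^\varepsilon=\min_i\big(T_1\Phi_i^\varepsilon+\Phi^\varepsilon-\Phi_i^\varepsilon\big)\in\mathcal K.$$

At a point of the open set $\Omega_\varepsilon=\{W^\varepsilon<\Phi^\varepsilon\}$, a minimizing index $i$ satisfies $T_1\Phi_i^\varepsilon<\Phi_i^\varepsilon$. So $W^\varepsilon$ is $1$-strict in $\Omega_\varepsilon$, by Lemma 10(ii). Since $W^\varepsilon\le\Phi^\varepsilon$, condition (11) holds for small $\varepsilon$ if $B(0,\ell)$ contains the support of $\lambda$.

By Proposition 11 and Lemma 6, it suffices to show that each compact subset of $\bigcup B_i$ lies in $\Omega_\varepsilon$ for all small $\varepsilon$. By joint continuity and compactness, this follows from the next claim.

**Claim.** For each $x\in B_i$ there are $t>0$ and $v\in\mathbb R^n$ such that
$$(1+t)^{k/2}\,\Phi_i^0(x+tv)+\tfrac k2t|v|^2<\Phi_i^0(x).\tag{14}$$

To prove it, translate so that $a_i=0$, and put $\rho=2r_i$. For $0<|v|<\rho$, choose $t=\rho^2/|v|^2-1$. Expanding squares shows that
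$$\frac{|x+tv-z|^2}{1+t}=|x-z|^2+\frac{(\rho^2-|v|^2)(\rho^2-|z-x+v|^2)}{\rho^2}=:D(v,z).$$
So the left side of (14) equals
$$\Psi(v)=\int_{B_i}D(v,z)^{-k/2}\,d\lambda(z)+\frac k2(\rho^2-|v|^2).$$
We show that $D(2x,z)>0$ for $z\in B_i$, and that $\Psi(2x)<\Phi_i^0(x)$. Then $v=2x$ works if $x\ne0$. If $x=0$, every sufficiently small $v\ne0$ works by continuity.

For $z\in B_i$, put
$$\alpha=1-\frac{4|x|^2}{\rho^2}\in(0,1],\qquad\beta=1-\frac{|x+z|^2}{\rho^2},\qquad\tau=\frac{|x-z|^2}{\rho^2}.$$
The parallelogram law and $|z|\le\rho/2$ give
$$\tau+\frac\alpha2\le\beta\le1.$$
In particular $D(2x,z)=\rho^2(\tau+\alpha\beta)>0$. If $\tau>0$, then
$$\begin{aligned}\tau^{-k/2}-(\tau+\alpha\beta)^{-k/2}&\ge\tau^{-k/2}\Big[1-\Big(1+\alpha+\frac{\alpha^2}{2\tau}\Big)^{-k/2}\Big]\\&\ge\Big(1-\frac\alpha2\Big)^{-k/2}-\Big(1+\frac\alpha2\Big)^{-k/2}\\&=\frac k2\int_{1-\alpha/2}^{1+\alpha/2}\zeta^{-p/2}\,d\zeta\ >\ \frac k2\alpha.\end{aligned}$$
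The second inequality holds because both factors decrease in $\tau$ and $\tau\le1-\alpha/2$. The last holds by strict convexity. If $\tau=0$, the left side is $+\infty$, so the same bound holds.

Multiply by $\rho^{-k}$, integrate over $B_i$, and use $\lambda(B_i)\ge\rho^p$. This gives
$$\Phi_i^0(x)-\int_{B_i}D(2x,z)^{-k/2}\,d\lambda(z)>\frac k2\alpha\rho^2=\frac k2\big(\rho^2-|2x|^2\big).$$
Thus $\Psi(2x)<\Phi_i^0(x)$, which proves the claim.

### The case $p=2$

Apply the results above with exponents $p_j\downarrow2$, and use Lemma 6. In part (b), first multiply $\lambda$ by $\max_i(2r_i)^{p_j-2}$, which tends to $1$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Fix $\theta>1$. The open sets $\Omega_N=\{\theta\sum_{i\le N}b_i\mathbf 1_{B(a_i,r_i)}\ge1\}$ increase with $N$ and cover $E$. By Proposition 7(a) and Lemma 5,
$$m\mu(\Omega_N)\le\Big(\theta\sum_ib_ir_i^m\Big)^{1/m}\|\delta V\|.$$
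Let $N\to\infty$ and then $\theta\to1$. ∎

### Proof of Theorem 2

Let $\mathcal S^m$ denote spherical Hausdorff measure. We use the standard density estimate [7, 2.10.19(3)]: for open $U$ and $t>0$,
$$t\,\mathcal S^m(U\cap\{\Theta^*>t\})\le\mu(U).$$
By outer regularity, $d\,\mathcal S^m(E)\le\mu(E)$ for every Borel set $E\subset\{\Theta^*\ge d\}$. Hence, for each $\varepsilon>0$, such a set has a countable cover by open balls with
$$\omega_m\sum_ir_i^m\le\mu(E)/d+\varepsilon.\tag{15}$$
Take $E=\{\Theta^*\ge d\}$, apply Theorem 1 with $b_i=1$, and let $\varepsilon\to0$. We obtain
$$m\mu(E)\le\Big(\frac{\mu(E)}{d\,\omega_m}\Big)^{1/m}\|\delta V\|,$$
which is the assertion. A unit disc of multiplicity $d$ has mass $d\omega_m$ and $\|\delta V\|=dm\omega_m$, so it gives equality. ∎

### Proof of Corollary 3

The varifold of $\Sigma$ has $\Theta^*\ge1$ almost everywhere and $\|\delta V\|\le|\partial\Sigma|+\int|H|$. So Theorem 2 gives (2).

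For almost every $t>0$, Sard's theorem and the same argument applied to $\{f>t\}$ give
$$c_m^{-1}|\{f>t\}|^{1-1/m}\le\mathcal H^{m-1}(\{f=t\})+|\partial\Sigma\cap\{f>t\}|+\int_{\{f>t\}}|H|.$$
Integrate in $t$. The coarea formula and Minkowski's inequality $\|f\|_{m/(m-1)}\le\int_0^\infty|\{f>t\}|^{1-1/m}dt$ yield (3).

Now suppose that equality holds in (2). Then
$$\mu(B(a,r))\le\omega_mr^m\qquad\text{for every ball.}\tag{16}$$
Indeed, suppose a ball $B$ violated (16). Add $B$ to a cover of $\{\Theta^*\ge1\}\setminus B$ as in (15). This covers $\mu$-almost all of $\mathbb R^n$ with $\omega_m\sum r_i^m<|\Sigma|$, and Theorem 1 makes (2) strict.

Near an interior point, taken to be the origin, write a sheet of $\Sigma$ as the graph of $\frac12A(z,z)+O(|z|^3)$, where $A$ is the second fundamental form at that point. Let $A^\circ$ be its trace-free part. For $e\in S^{m-1}$, put $q(e)=\frac12A(e,e)$, and let $\bar q$ be the mean of $q$. The mean of $|q-\bar q|^2$ is $|A^\circ|^2/(2m(m+2))$.

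The part of the graph inside $B(r^2\bar q,r)$ lies over the region
$$|z|<r\Big(1-\frac{r^2}2\big|q(z/|z|)-\bar q\big|^2+O(r^3)\Big).$$
The area element is $1+\frac12|A(z,\cdot)|^2+O(|z|^3)$. So this part has area
$$\omega_mr^m\Big(1+\frac{2|A|^2-|A^\circ|^2}{4(m+2)}\,r^2+O(r^3)\Big).$$
Since $|A^\circ|\le|A|$, (16) forces $A=0$. It also excludes interior double points.

Strict subadditivity of $t^{1-1/m}$, together with (2) for each component, shows that $\Sigma$ is connected. Thus its interior is a domain in an $m$-plane. The equality case of the classical isoperimetric inequality shows that $\Sigma$ is a round disc. ∎

### Proof of Theorem 4

**(a)** Let $0<d'<d$. Let $U$ be the union of all open balls $B(a,r)$ with $\mu(B(a,r))>d'\omega_mr^m$. Slightly enlarging closed balls shows that $\{M\ge d\}\subset U$.

Cover a compact set $K\subset U$ by finitely many of these balls $B_i$. Partition $\bigcup B_i$ into cells according to which of the balls contain a point. In each nonempty cell $C$, place one atom of mass $2^m\mu(C)/(d'\omega_m)$. The resulting measure $\lambda$ satisfies
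$$\lambda(B_i)\ge(2r_i)^m,\qquad\lambda(\mathbb R^n)\le\frac{2^m\mu(U)}{d'\omega_m}.$$
Proposition 7(b) and Lemma 5 give
$$m\mu(K)\le2\Big(\frac{\mu(U)}{d'\omega_m}\Big)^{1/m}\|\delta V\|.$$
Exhaust $U$ by compact sets, and let $d'\uparrow d$.

**(b)** Take $n=m$ and $\mu=f\mathcal L^m$. Then $\|\delta V\|$ is the total variation of $f$. For $0<\varepsilon<1$, choose
$$f=\mathbf 1_{B(0,1)}+\varepsilon^{2-m}\mathbf 1_{B(0,\varepsilon)}.$$
Then $\|\delta V\|=m\omega_m(1+\varepsilon)$ and $\mu(B(0,1))\ge\omega_m$.

Each point of $B(0,1)$ lies in a closed ball of radius $(1+\varepsilon)/2$ containing $B(0,\varepsilon)$. Hence $M\ge\varepsilon^2\big(2/(1+\varepsilon)\big)^m$ on $B(0,1)$. Inequality (1) gives
$$\gamma(m)\ge2\varepsilon^{2/m}(1+\varepsilon)^{-2}c_m.$$
Take $\varepsilon=1/m$.

**(c)** Again take $n=m$. Let $f=\mathbf 1_{B(0,1)}+\mathbf 1_{B(0,t)}$, where $t=1+\varepsilon$ and $\varepsilon>0$ is small. Then $M=2$ on $B(0,1)$.

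Each point of $B(0,t)\setminus B(0,1)$ lies in a ball of radius $1/2$ internally tangent to $\partial B(0,t)$. The part of that ball outside $B(0,1)$ has thickness $O(\varepsilon)$ and diameter $O(\sqrt\varepsilon)$. So $M\ge d$ on $B(0,t)$, for some $d=2-O(\varepsilon^{(m+1)/2})$. By (1),
$$\frac{\gamma(m)}{c_m}\ge\Big(\frac d2\Big)^{1/m}\,\frac{\big(\frac{1+t^m}2\big)^{1-1/m}}{\frac{1+t^{m-1}}2}=1+\frac{m-1}8\varepsilon^2+O\big(\varepsilon^3+\varepsilon^{(m+1)/2}\big).$$
For $m\ge4$ and small $\varepsilon$, this exceeds $1$.

**(d)** We use the fact, familiar from the Ahlfors–Beurling estimate [2], that the positive superlevel sets of $z\mapsto z\cdot\nu/|z|^2$ are balls.

Normalize $d=1$. Write $\delta V(X)=\int X\cdot\nu\,d\sigma$ with $|\nu|=1$, and define $\rho$ by $\sigma(\mathbb R^n)=\|\delta V\|=2\pi\rho$. Let $x\in Z_1$ with corresponding radius $r$, and let $r'>r$.

Choose a smooth nondecreasing $g:[0,\infty)\to[0,1]$ with $g(\tau)=\tau/r'^2$ for $\tau\le r^2$. The smooth bounded field
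$$X(y)=g(|y-x|^2)\,\frac{y-x}{|y-x|^2}$$
has nonnegative divergence on every $2$-plane, equal to $2/r'^2$ on $\bar B(x,r)$. Cut it off as in Lemma 5 and let $r'\downarrow r$. This gives
$$2\pi\le\int_{y\ne x}\frac{((y-x)\cdot\nu(y))_+}{|y-x|^2}\,d\sigma(y)=\int\!\!\int_0^\infty\mathbf 1_{B(y-s\nu(y),s)}(x)\,\frac{ds}{2s^2}\,d\sigma(y).$$
In particular $\rho>0$ unless $Z_1$ is empty. The range $s\ge\rho$ contributes at most $\sigma(\mathbb R^n)/(2\rho)=\pi$. Therefore
$$\int\!\!\int_0^\rho\mathbf 1_{B(y-s\nu(y),s)}(x)\,\frac{ds}{2\pi s^2}\,d\sigma(y)\ge1\qquad(x\in Z_1).$$
The integral of $s^2$ against the measure $ds\,d\sigma/(2\pi s^2)$ on $\mathbb R^n\times(0,\rho)$ equals $\rho^2$.

Given $\varepsilon>0$, partition this parameter space into countably many Borel cells so that the balls of each cell lie in a single ball, whose radius is at most $1+\varepsilon$ times each of theirs. Give that ball the measure of the cell as its weight. Theorem 1 yields
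$$2\mu(Z_1)\le(1+\varepsilon)\rho\,\|\delta V\|.$$
Letting $\varepsilon\to0$ gives $4\pi\mu(Z_1)\le\|\delta V\|^2$. A flat disc gives equality. ∎

## References

1. W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972), 417–491.
2. L. Ahlfors and A. Beurling, *Conformal invariants and function-theoretic null-sets*, Acta Math. 83 (1950), 101–129.
3. F. Almgren, *Optimal isoperimetric inequalities*, Indiana Univ. Math. J. 35 (1986), 451–547.
4. S. Brendle, *A sharp bound for the area of minimal surfaces in the unit ball*, Geom. Funct. Anal. 22 (2012), 621–626.
5. S. Brendle, *The isoperimetric inequality for a minimal submanifold in Euclidean space*, J. Amer. Math. Soc. 34 (2021), 595–603.
6. J. S. Case and D. Mengesha, *The sharp $L^2$-Michael–Simon inequality*, arXiv:2610.12309.
7. H. Federer, *Geometric Measure Theory*, Springer, 1969.
8. M. Gaudet, *Alexandrov's theorem for integral varifolds and applications to geometric inequalities*, arXiv:2609.20628.
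9. B.-X. Han and Z.-F. Xu, *Optimal transport and the ABP method in higher codimension*, arXiv:2608.27248.
10. F. R. Harvey and H. B. Lawson, *$p$-convexity, $p$-plurisubharmonicity and the Levi problem*, Indiana Univ. Math. J. 62 (2013), 149–169.
11. H. Ishii and P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990), 26–78.
12. A. Li and Y. Y. Li, *On some conformally invariant fully nonlinear equations*, Comm. Pure Appl. Math. 56 (2003), 1416–1464.
13. U. Menne and C. Scharrer, *An isoperimetric inequality for diffused surfaces*, Kodai Math. J. 41 (2018), 70–85; arXiv:1612.03823.
14. J. H. Michael and L. M. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973), 361–379.
15. M. Sakai, *Sharp estimates of the distance from a fixed point to the frontier of a Hele-Shaw flow*, Potential Anal. 8 (1998), 277–302.
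16. M. Santilli, *The optimal isoperimetric inequality for varifolds*, arXiv:2609.24716.
17. R. Tsiamis, *The sharp isoperimetric inequality for varifolds in codimension two*, arXiv:2609.22447.
18. Z.-F. Xu and Z.-N. Zhu, *Sharp Sobolev inequalities on minimal immersions via optimal transport*, arXiv:2610.13052.
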